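\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,top=3cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{enumerate}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{fact*}{Fact}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fp}{\mathfrak{p}}
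\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\e}{\varepsilon}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Nm}{\mathrm{N}}

\title[Small heights and class groups of normal CM fields]{Small heights and the exponent of the class group of normal CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In 2003 Amoroso and Dvornicich showed, under the Generalized Riemann Hypothesis, that the exponent of the class group of a CM field tends to infinity with the degree. We prove this without any hypothesis for all CM fields which are normal over $\Q$: in degree $n$ the exponent is at least $c(\e)n^{1/18-\e}$, with an effective constant.
\end{abstract}

\maketitle

\section{Introduction}
\label{intro}

Let $K$ be a CM field, that is, a totally imaginary quadratic extension of a totally real number field. We write $n$ for its degree and $\Delta_K$ for the absolute value of its discriminant. The class group of $K$ is expected to be large. As far as its order is concerned much is known: by the work of Stark~\cite{Stark} and Odlyzko~\cite{Odlyzko}, only finitely many normal CM fields have a given class number. These analytic results do not prevent the class group from being, for instance, a very large group of exponent $7$.

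The study of the exponent began with imaginary quadratic fields. Boyd and Kisilevsky~\cite{BoydKisilevsky} and Weinberger~\cite{Weinberger} proved that it tends to infinity under the Generalized Riemann Hypothesis (GRH); see~\cite{HeathBrown} for unconditional results on particular exponents. Louboutin and Okazaki~\cite{LouboutinOkazaki} extended the conditional result to CM fields of any fixed degree, and they proposed the following statement, in which the degree is allowed to vary.

\begin{conjecture}
\label{conj:LO}
The exponent of the class group of a CM field $K$ tends to infinity with $\Delta_K$.
\end{conjecture}

The conjecture has two parts: the exponent should grow with the discriminant when the degree is fixed, and it should grow with the degree, whatever the discriminant. Amoroso and Dvornicich~\cite{AmorosoDvornicich2003} proved the second part under GRH, with the lower bound $c(\e)n^{1-\e}$. Their argument runs as follows. If the exponent is small, each prime ideal $\fp\neq\bar\fp$ of small norm gives an element of $K$ of small Weil height. By a theorem of Amoroso and David~\cite{AmorosoDavid}, a number field cannot contain many multiplicatively independent elements of this kind.

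The role of GRH is to supply the prime ideals. For cyclotomic fields they are provided by Linnik's theorem, and one can then use the height bound of~\cite{AmorosoDvornicich2000}. A fixed zero-free half-plane for $\zeta_K$ would also be enough. One has recently been announced by OpenAI for Dirichlet $L$-functions, which covers abelian fields, but we know of none for general normal fields. The unconditional theorem of Lagarias, Montgomery and Odlyzko~\cite{LMO} gives a totally split prime below a fixed power of $\Delta_K$. The resulting element has height of the order of the exponent times $\frac1n\log\Delta_K$, which is too large to give any information.

The purpose of this article is to prove the second part of Conjecture~\ref{conj:LO} unconditionally for normal fields, with no restriction on the Galois group or on the ramification. It is convenient to work with a divisor of the exponent.

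\begin{definition}
For a CM field $K$, we let $E_K$ be the least integer $E\geq1$ such that $(\fa/\bar\fa)^{E}$ is principal for every non-zero ideal $\fa$ of $K$.
\end{definition}

We shall prove:

\begin{theorem}
\label{teo:main}
For every $\e>0$ there is an effectively computable $c(\e)>0$ such that every CM field $K$ of degree $n$ which is normal over $\Q$ satisfies
$$
E_K\geq c(\e)\,n^{1/18-\e}.
$$
In particular, the same bound holds for the exponent of the class group of $K$.
\end{theorem}

Together with Hermite's theorem, this gives:

\begin{corollary}
\label{cor:finite}
Let $E\geq1$. The normal CM fields whose class group has exponent at most $E$ have bounded degree, so that only finitely many Galois groups occur among them. Only finitely many of them are unramified outside a given finite set of primes.
\end{corollary}

One step of the proof does not require normality, and we state it separately.

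\begin{theorem}
\label{teo:abelian}
For every $\e>0$ there is an effectively computable $c(\e)>0$ with the following property. If a CM field $K$ of degree $n$ is an abelian extension of degree $a$ of one of its subfields, then $E_K\geq c(\e)\,a^{1/2}n^{-\e}$.
\end{theorem}

These results do not prove the whole of Conjecture~\ref{conj:LO}. They say nothing about the growth of the exponent in a fixed degree, and for non-normal fields we only have Theorem~\ref{teo:abelian}.

Two difficulties have to be overcome in order to dispense with GRH. The first is that the prime ideals we can produce have norm larger than the root discriminant $\Delta_K^{1/n}$, which may be arbitrarily large in terms of $n$. We thus need a lower bound for heights which is proportional to $\frac1n\log\Delta_K$ and loses much less than the factor $n$ of Silverman's inequality~\cite{Silverman}. We obtain it from the fact that the prime ideals at our disposal are very numerous.

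The second difficulty is to gain a power of $n$ over the bound of~\cite{LMO}, for every Galois group. If the group has an element of large order, or a large Sylow $2$-subgroup, this can be done with Weiss' generalization~\cite{Weiss} of Linnik's theorem. Otherwise it has many elements of odd order, and we reach them by a Diophantine argument based on the Frobenius congruence. The mechanism of this argument is due to OpenAI~\cite{OpenAI}, where Landau--Siegel zeros are excluded by an interpolation determinant which involves only three of the four embeddings of a biquadratic field. We adapt it to an arbitrary normal field, using an auxiliary polynomial and Philippon's zero estimate to keep the dependence on the degree under control. The adaptation is proved in full, and no result of~\cite{OpenAI} is used.\\

\noindent{\bf Plan of the paper.}~\par

Section~\ref{sect:preliminary} fixes the notation and states the four theorems that we take from the literature.

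In Section~\ref{sect:dio} we show that a field generated by many elements of small height has a small discriminant. We deduce a lower bound for $E_K$ in the presence of many prime ideals $\fp\neq\bar\fp$ of small norm (Proposition~\ref{prop:machine}). As a first application we prove Theorem~\ref{teo:abelian}.

Section~\ref{sect:frobenius} contains the auxiliary polynomial argument, which produces primes with Frobenius in a given large subset of the Galois group.

In Section~\ref{sect:split} we combine the two sources of primes. The choice between them is made by an elementary lemma on finite groups, proved in Appendix~\ref{groups}.

Theorem~\ref{teo:main} is proved in Section~\ref{sect:proofs}.

\section{Notation and preliminary results}
\label{sect:preliminary}

All number fields are subfields of $\C$. For a number field $K$ we denote by $\cO_K$ its ring of integers, by $n_K$ its degree and by $\Delta_K$ the absolute value of its discriminant. We put
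$$
R_K=\frac{\log\Delta_K}{n_K},\qquad \cL_K=R_K+\log(2n_K).
$$
If $F\subseteq K$ then $R_F\leq R_K$. If $K/\Q$ is normal, every ramified prime divides $\Delta_K$ at least $n_K/2$ times, so that
\begin{equation}
\label{eq:ramified}
\sum_{p\mid\Delta_K}\log p\leq 2R_K.
\end{equation}
We write $h$ for the absolute logarithmic Weil height and $\Nm$ for the absolute norm of an ideal. The constants implied by $\ll$ and $\gg$ are effective, and they are absolute unless a subscript indicates otherwise.

For $x\in K$ we let $\|x\|=\max_\sigma|\sigma x|$, where $\sigma$ runs over the embeddings of $K$ in~$\C$. This extends to a norm on $K\otimes\R$. We normalize the Haar measure on $K\otimes\R$ by giving volume $2^{n_K}$ to the unit ball. Then $\cO_K$ has covolume $(2/\pi)^{r_2}\Delta_K^{1/2}\leq\Delta_K^{1/2}$, where $r_2$ is the number of complex places.

The following lemma is known (see~\cite{BSTTTZ} and~\cite{Couveignes}). We include the proof since we need it to be uniform in the degree.

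\begin{lemma}
\label{lem:basis}
Every number field $K$ has a $\Q$-basis consisting of algebraic integers $\omega$ with $\|\omega\|\leq e^{2R_K}$.
\end{lemma}
\begin{proof}
Let $n=n_K$. The successive minima of $\cO_K$ satisfy $1\leq\lambda_1\leq\dots\leq\lambda_n$ and $\lambda_1\cdots\lambda_n\leq\Delta_K^{1/2}$. For $k=\lfloor n/2\rfloor+1$ we get $\lambda_k^{n/2}\leq\Delta_K^{1/2}$. Hence the integers $x$ with $\|x\|\leq e^{R_K}$ span a subspace $V$ of dimension $>n/2$. If $\ell$ is a non-zero linear form on $K$, the bilinear form $\ell(xy)$ is non-degenerate and cannot vanish on $V\times V$. So the products of two such integers span $K$.
\end{proof}

Let $K$ be a CM field. Complex conjugation is an automorphism $\tau\colon x\mapsto\bar x$ of $K$, and $\sigma(\bar x)=\overline{\sigma(x)}$ for every embedding $\sigma$. In particular, $\tau$ is central in $\Gal(K/\Q)$ when $K$ is normal. For every prime ideal $\fp\neq\bar\fp$ we fix a generator $\gamma$ of $(\fp/\bar\fp)^{E_K}$ and we put $\alpha_\fp=\gamma/\bar\gamma$. All the conjugates of $\alpha_\fp$ have absolute value $1$, and
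\begin{equation}
\label{eq:alpha}
(\alpha_\fp)=(\fp/\bar\fp)^{2E_K},\qquad h(\alpha_\fp)=\frac{2E_K\log\Nm\fp}{n_K}.
\end{equation}

We now state the results that we quote. The first is due to Amoroso and David~\cite{AmorosoDavid}; explicit constants are given in~\cite{AmorosoViada}.

\begin{theorem}
\label{teo:AD}
For every $r\geq1$ there are effective constants $c(r),\kappa(r)>0$ such that any multiplicatively independent elements $\alpha_1,\dots,\alpha_r$ of a number field of degree $n$ satisfy
$$
h(\alpha_1)\cdots h(\alpha_r)\geq c(r)\,n^{-1}(\log 3n)^{-\kappa(r)}.
$$
\end{theorem}

The second is the linear analogue of Kneser's addition theorem, proved by Hou, Leung and Xiang~\cite{HLX}. For $\Q$-subspaces $V$, $W$ of a number field $F$, we write $VW$ for the span of the products $vw$. The {\sl stabilizer} of a non-zero subspace $V$ is the subfield $\{x\in F: xV\subseteq V\}$.

\begin{theorem}
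\label{teo:kneser}
If $V,W\neq0$ and $S$ is the stabilizer of $VW$, then
$$
\dim_\Q VW\geq\dim_\Q V+\dim_\Q W-\dim_\Q S.
$$
\end{theorem}

The third is the zero estimate of Philippon~\cite[Th\'eor\`eme 2.1]{Philippon}, for a vector group and without multiplicities.

\begin{theorem}
\label{teo:zero}
Let $\Sigma$ be a finite subset of $\C^m$ containing $0$, and let $A\geq1$ be an integer. Suppose that a non-zero polynomial of total degree at most $A$ vanishes at all the sums of $m$ elements of $\Sigma$. Then there is a vector subspace $W\neq\C^m$ such that the image of $\Sigma$ in $\C^m/W$ has at most $(2A)^{m-\dim W}$ elements.
\end{theorem}

The last one is Linnik's theorem for abelian extensions of number fields, due to Weiss~\cite{Weiss}. The form below is a weak consequence of the work of Thorner and Zaman (\cite[Theorem 3.1]{TZ17}; see also~\cite{TZ19}).

\begin{theorem}
\label{teo:weiss}
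There is an effective absolute constant $c_1$ with the following property. Let $L/F$ be an abelian extension of number fields, let $Q$ be the largest norm of the conductor of a character of $\Gal(L/F)$, and put $\cQ=2\Delta_F\,Q\,n_F^{n_F}$. For $X\geq\cQ^{c_1}$, the number of prime ideals of $F$ of norm at most $X$ which split completely in $L$ is at least
$$
\frac{X}{\cQ^{c_1}[L:F]\log X}.
$$
\end{theorem}

We shall use it in the following way.

\begin{corollary}
\label{cor:weiss}
There is an effective absolute constant $c_2\geq2$ with the following property. Let $F\subseteq L\subseteq K$ be number fields with $L/F$ abelian, and let $\log X\geq c_2n_F\cL_K$. Then at least $X^{1/2}$ primes $p\leq X$ are unramified in $K$ and lie below a prime ideal of degree one of $L$.
\end{corollary}
\begin{proof}
Let $k=[L:F]$ and $n=n_K$, and let $\mathfrak f$ be the least common multiple of the conductors of the characters of $\Gal(L/F)$. Fix a prime ideal dividing $\mathfrak f$. The characters whose conductor has smaller valuation than $\mathfrak f$ at this prime form a proper subgroup. The conductor--discriminant formula then gives $\Delta_L\geq\Delta_F^k(\Nm\mathfrak f)^{k/2}$. Hence $\log(\Delta_FQ)\leq2n_FR_L$, and $\log\cQ\leq2n_F\cL_K$.

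It follows that $\cQ\leq X^{2/c_2}$, and that $2n$ and $R_K$ are at most $X^{1/c_2}$. Among the prime ideals counted in Theorem~\ref{teo:weiss}, at most $nX^{1/2}$ have degree $\geq2$ and at most $2n^2R_K$ divide $\Delta_K$. If $c_2$ is large enough, at least $nX^{1/2}$ remain. They lie above at least $X^{1/2}$ rational primes.
\end{proof}

\section{Diophantine results}
\label{sect:dio}

We begin with an upper bound for the discriminant of a field generated by many elements of small height. As in~\cite{Silverman}, it comes from a basis made of monomials in the generators. The point is that monomials of low degree are enough when the generators are numerous.

\begin{proposition}
\label{prop:disc}
Let $F$ be a number field of degree $n$, generated by a finite set $\cA$ with $\#\cA\geq2$. Assume that every $\alpha\in\cA$ has height at most $\eta$ and has all its conjugates on the unit circle. Then
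$$
R_F\ll\log 2n+\frac{n\,\eta\,(1+\eta)(\log2n)^2}{\log\#\cA}.
$$
\end{proposition}
\begin{proof}
For $\alpha\in\cA$ let $\fb(\alpha)=\{x\in\cO_F: x\alpha\in\cO_F\}$. The archimedean places do not contribute to the height of $\alpha$, so $\log\Nm\fb(\alpha)=nh(\alpha)\leq n\eta$.

We put $V_0=\Q$. As long as possible, we choose $\alpha_i\in\cA$ such that $V_i=V_{i-1}+\alpha_iV_{i-1}$ has dimension $>\frac32\dim V_{i-1}$. The process stops after $l\leq3\log n$ steps. Let $V=V_l$ and $m=\dim V$, so that
\begin{equation}
\label{eq:stop}
\dim(V+\alpha V)\leq\tfrac32m\qquad\hbox{for every }\alpha\in\cA.
\end{equation}
The space $V$ contains $1$, and it has a basis $x_1,\dots,x_m$ of products of the shape $\prod_{i\in I}\alpha_i$ with $I\subseteq\{1,\dots,l\}$. These products lie in $\fb^{-1}$, where $\fb=\fb(\alpha_1)\cdots\fb(\alpha_l)$.

\begin{fact*}
We have $\log\#\cA\ll m(1+\eta)\log2n$.
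\end{fact*}

To see this, put $t=(l+1)\eta$ and $B=\lceil(5ne^t)^3\rceil$, and let $\alpha\in\cA$. Consider the numbers
$$
y=\sum_{j=1}^mu_jx_j-\alpha\sum_{j=1}^mv_jx_j,\qquad u_j,v_j\in\{0,1,\dots,B\}.
$$
They satisfy $\|y\|\leq2mB$ and lie in $(\fb\,\fb(\alpha))^{-1}$. A non-zero element $z$ of this fractional ideal has norm at least $e^{-nt}$ in absolute value, whence $\|z\|\geq e^{-t}$. By~\eqref{eq:stop}, the numbers $y$ lie in a real subspace of $F\otimes\R$ of dimension at most $\frac32m$. Comparing the volumes of balls in this subspace, we find that they take at most
$$
(1+4mBe^t)^{3m/2}\leq(5nBe^t)^{3m/2}\leq B^{2m}
$$
distinct values. Two of the $(B+1)^{2m}$ choices of $(u,v)$ thus give the same value. By subtraction, $\sum u_jx_j=\alpha\sum v_jx_j$ for some integers $u_j,v_j$ of absolute value at most $B$, not all zero. Since the $x_j$ are linearly independent, $\sum v_jx_j\neq0$, and so these integers determine $\alpha$. Therefore $\#\cA\leq(2B+1)^{2m}$, which proves the Fact.

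We now choose $\beta_1,\dots,\beta_s\in\cA$ which generate $F$, with $s\leq\log_2n$, and we put
$$
W=V+\Q\beta_1+\dots+\Q\beta_s,\qquad k=\lceil2n/m\rceil\leq3n/m.
$$
We claim that $W^k=F$. Assume the contrary, and let $S$ be the stabilizer of $W^k$. Then $S\neq F$. The $S$-vector space $U=SW$ contains $1$ and generates $F$, so it strictly contains $S$ and $\dim U\geq2\dim S$. Moreover $U^k=W^k$. For $1\leq j\leq k$ the stabilizer of $U^j$ contains $S$ and stabilizes $U^k$, hence it is equal to $S$. By Theorem~\ref{teo:kneser},
$$
\dim W^k\geq\dim U+(k-1)(\dim U-\dim S)\geq\frac{k+1}2\,m>n,
$$
which is absurd.

Let $\fc=\fb\,\fb(\beta_1)\cdots\fb(\beta_s)$, so that $\log\Nm\fc\leq5n\eta\log n$. By the claim, $F$ has a basis contained in $\fc^{-k}$ whose elements have all their conjugates on the unit circle. In absolute value, the discriminant of this basis is at least $\Delta_F(\Nm\fc)^{-2k}$, and it is at most $n^n$ by Hadamard's inequality. Thus
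$$
R_F\leq\log n+30\,\frac nm\,\eta\log n,
$$
and we conclude by the Fact.
\end{proof}

The next proposition is the lower bound for $E_K$ on which both theorems rest.

\begin{proposition}
\label{prop:machine}
Let $\e>0$ and $r=2+\lceil4/\e\rceil$. Let $K$ be a CM field of degree $n$, and let $\cP$ be a set of at least $\max(r,X^{1/2})$ primes $p\leq X$. Assume that for each $p\in\cP$ we are given a prime ideal $\fp\mid p$ of $K$, of residue degree at most $f$, with $\fp\neq\bar\fp$. Let $F$ be the field generated by the corresponding numbers $\sigma\alpha_\fp$, for $\sigma\in\Aut(K)$. Then
$$
(E_Kf)^2\log X\gg_\e n^{1-\e}\,(R_F+\log2n).
$$
\end{proposition}
\begin{proof}
By~\eqref{eq:alpha}, the numbers $\sigma\alpha_\fp$ have height at most
$$
\eta=\frac{2E_Kf\log X}{n}.
$$
The $\alpha_\fp$ are multiplicatively independent, because their divisors lie above distinct rational primes. Theorem~\ref{teo:AD}, applied to $r$ of them, gives $\eta\gg_\e n^{-2/r}$. Hence $1+\eta\ll_\e n^{\e/2}\eta$.

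The set $\cA$ of the $\sigma\alpha_\fp$ has at least $X^{1/2}$ elements, so that $n\eta/\log\#\cA\leq4E_Kf$. Since $n_F\leq n$, Proposition~\ref{prop:disc} yields
$$
R_F+\log2n\ll E_Kf\,(1+\eta)(\log2n)^2\ll_\e E_Kf\,\eta\,n^\e.
$$
It remains to substitute the value of $\eta$.
\end{proof}

As a first application we treat fields with a large abelian group of automorphisms.

\begin{proof}[Proof of Theorem~\ref{teo:abelian}]
Let $r$ be as in Proposition~\ref{prop:machine}. Since $E_K\geq1$, we may assume $n\geq r$. We apply Corollary~\ref{cor:weiss} with $L=K$, over the given subfield of degree $n/a$, and with $\log X=c_2(n/a)\cL_K$. We obtain at least $X^{1/2}\geq n$ primes $p\leq X$, each lying below a prime ideal $\fp$ of $K$ which is unramified and of degree one.

Such a prime ideal is split over the maximal real subfield, so $\fp\neq\bar\fp$. Moreover $\alpha_\fp$ generates $K$. Indeed, $\fp$ is the only prime ideal at which $\alpha_\fp$ has positive valuation. It is therefore the only prime of $K$ above $\fp\cap\Q(\alpha_\fp)$, and its local degree is~$1$.

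We may thus apply Proposition~\ref{prop:machine} with $f=1$ and $F=K$. It gives $E_K^2(n/a)\cL_K\gg_\e n^{1-\e}\cL_K$, that is, $E_K^2\gg_\e a\,n^{-\e}$.
\end{proof}

\section{Frobenius elements in a large set}
\label{sect:frobenius}

Throughout this section $K/\Q$ is a normal extension of degree $n\geq2$ with Galois group $G$, and $M\subseteq G\setminus\{1\}$ is a non-empty union of conjugacy classes. We put $\delta=\#M/n$, so that $1/n\leq\delta<1$. We denote by $\cP_M$ the set of primes which are unramified in $K$ and whose Frobenius class is contained in $M\cup\{1\}$.

\begin{proposition}
\label{prop:mertens}
For every integer $A\geq(2n)^4$,
$$
\sum_{p\in\cP_M,\;p\leq A}\frac{\log p}{p}\geq\frac\delta2\log A-15\cL_K.
$$
\end{proposition}

We consider polynomials in the conjugates $g\theta$ of an integer $\theta\in\cO_K$, leaving out those with $g\in M$. Each prime outside $\cP_M$ gives a Frobenius congruence among the conjugates that we keep. If there are too many such primes, we can build an integer-valued polynomial which is small, hence zero, on a large box. This will contradict the zero estimate.

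Let $T=G\setminus M$ and $m=\#T=(1-\delta)n$. Note that $1\in T$ and $m\leq n-1$. For $\theta\in K$ we put $\iota(\theta)=(g\theta)_{g\in T}\in\C^T$, and we let
$$
\Theta=e^{2\cL_K}A^{1-\delta}.
$$

\begin{lemma}
\label{lem:nonvanishing}
Let $P\in\C[Y_g:g\in T]$ be a non-zero polynomial of total degree at most $A$. Then $P(\iota(\theta))\neq0$ for some $\theta\in\cO_K$ with $\|\theta\|\leq\Theta$.
\end{lemma}
\begin{proof}
Let $\omega_1,\dots,\omega_n$ be the basis of Lemma~\ref{lem:basis}, let $B=\lfloor(2A)^{1-\delta}\rfloor+1\leq4A^{1-\delta}$, and let
$$
\Omega=\{b_1\omega_1+\dots+b_n\omega_n: b_i\in\Z,\ 0\leq b_i<B\}.
$$
A sum $\theta$ of $m$ elements of $\Omega$ satisfies $\|\theta\|\leq n^2Be^{2R_K}\leq\Theta$. So if the lemma fails, Theorem~\ref{teo:zero} provides a subspace $W\neq\C^T$ such that $\iota(\Omega)$ has at most $(2A)^{m-\dim W}$ classes modulo $W$.

Let $\theta_1,\dots,\theta_k$ be a basis of the $\Q$-vector space $\iota^{-1}(W)$. The matrix $(g\theta_j)$, with rows indexed by $g\in G$, has rank $k$. Choose a set $S\subseteq G$ of $k$ linearly independent rows. Applying $\sigma\in G$ to the corresponding minor, we see that the rows indexed by $\sigma S$ are linearly independent too. The mean value of $\#(\sigma S\cap T)$ over $\sigma\in G$ is $k(1-\delta)$. Hence the rows indexed by $T$ have rank at least $k(1-\delta)$, and so $\dim W\geq k(1-\delta)$. In other words,
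$$
n-k\geq\frac{m-\dim W}{1-\delta}.
$$
Now $n-k$ of the $\omega_i$ are linearly independent modulo $\iota^{-1}(W)$, so $\iota(\Omega)$ has at least $B^{n-k}$ classes modulo $W$. As $m-\dim W\geq1$, we get $B\leq(2A)^{1-\delta}$, contrary to the choice of $B$.
\end{proof}

The auxiliary polynomial will have most of its degree in the variable $Y_1$ attached to the identity of $G$. Put $w=2n^2$ and
$$
\cM=\Big\{\mu\in\Z_{\geq0}^T:\ \mu_1+w\sum_{g\neq1}\mu_g\leq A\Big\}.
$$
We write $|\mu|=\sum_g\mu_g$ and $Y^\mu=\prod_gY_g^{\mu_g}$. We denote by $\langle\,\cdot\,\rangle$ the mean value over $\mu\in\cM$, and we put $u=\langle\mu_1\rangle$.

\begin{lemma}
\label{lem:means}
We have $u\geq A/n$, $\ \langle|\mu|\rangle\leq(1+\delta/2)u$ and $\log(2\#\cM)\leq u$.
\end{lemma}
\begin{proof}
Let $g\neq1$. Fix the residue of $\mu_1$ modulo $w$ and all the coordinates other than $\mu_1$ and $\mu_g$. The condition defining $\cM$ is then symmetric in $\mu_g$ and $\lfloor\mu_1/w\rfloor$. Hence $\langle\mu_g\rangle\leq u/w$, and $\langle|\mu|\rangle\leq(1+n/w)u\leq(1+\delta/2)u$.

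In the same way $A-\mu_1-w\sum_{g\neq1}\mu_g$ has the same mean value as $\mu_1$. Thus $A\leq2u+(m-1)u\leq nu$.

Finally $2\#\cM\leq(A+1)^n$, and $n^2\log(A+1)\leq A$ because $A\geq(2n)^4$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:mertens}]
Let $\cP'$ be the set of primes $p$ with $w<p\leq A/n$ which are unramified in $K$ and do not belong to $\cP_M$. Let $p\in\cP'$ and let $\fp\mid p$ be a prime ideal of $K$. Its Frobenius element $\phi$ lies in $T\setminus\{1\}$. Since $\fp$ is unramified,
\begin{equation}
\label{eq:frob}
\frac{\theta^p-\phi\theta}{p}\ \hbox{ is $\fp$-integral for every }\theta\in\cO_K.
\end{equation}
For $\mu\in\cM$ we put $k=\lfloor\mu_1/p\rfloor$ and
$$
P_{\mu,\fp}=\left(\frac{Y_1^p-Y_\phi}{p}\right)^{k}Y_1^{\mu_1-pk}\prod_{g\neq1}Y_g^{\mu_g}.
$$
As $p>w$, the exponents of all the monomials of $P_{\mu,\fp}$ belong to $\cM$. Moreover $P_{\mu,\fp}$ is the sum of $p^{-k}Y^\mu$ and of terms of smaller degree in $Y_1$. For the prime ideals $\fp$ which do not lie above $\cP'$ we simply put $P_{\mu,\fp}=Y^\mu$.

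Let $\Lambda$ be the $\cO_K$-lattice in $\bigoplus_{\mu\in\cM}KY^\mu$ whose localization at each $\fp$ has the basis $(P_{\mu,\fp})_{\mu\in\cM}$. By~\eqref{eq:frob},
\begin{equation}
\label{eq:integral}
P(\iota(\theta))\in\cO_K\qquad\hbox{for all }P\in\Lambda\hbox{ and }\theta\in\cO_K.
\end{equation}
The matrices which express these bases in terms of the monomials are triangular, and $\prod_{\fp\mid p}\Nm\fp=p^n$ for $p\in\cP'$. So the covolume of $\Lambda$ in $(K\otimes\R)^\cM$ is at most
$$
\exp\big(n\,\#\cM\,(\tfrac12R_K-\Gamma)\big),\qquad\hbox{where}\quad\Gamma=\sum_{p\in\cP'}\big\langle\lfloor\mu_1/p\rfloor\big\rangle\log p.
$$
By Chebyshev's bound $\sum_{p\leq x}\log p\leq2x$ and by Lemma~\ref{lem:means},
\begin{equation}
\label{eq:gain}
\Gamma\geq\sum_{p\in\cP'}\Big(\frac up-1\Big)\log p\geq u\Big(\sum_{p\in\cP'}\frac{\log p}p-2\Big).
\end{equation}

Put $\rho_\mu=\Theta^{-|\mu|}/(2\#\cM)$. We claim that
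\begin{equation}
\label{eq:mink}
\langle\log\rho_\mu\rangle<\tfrac12R_K-\Gamma.
\end{equation}
Otherwise Minkowski's theorem gives a non-zero $P=\sum_\mu c_\mu Y^\mu\in\Lambda$ with $\|c_\mu\|\leq\rho_\mu$ for every $\mu$. If $\theta\in\cO_K$ and $\|\theta\|\leq\Theta$, then
$$
\|P(\iota(\theta))\|\leq\sum_\mu\rho_\mu\Theta^{|\mu|}=\frac12,
$$
and so $P(\iota(\theta))=0$ by~\eqref{eq:integral}. This contradicts Lemma~\ref{lem:nonvanishing}.

We combine~\eqref{eq:gain} and~\eqref{eq:mink} and divide by $u\geq1$. Using Lemma~\ref{lem:means} and the inequality $(1+\delta/2)(1-\delta)\leq1-\delta/2$, we find
$$
\sum_{p\in\cP'}\frac{\log p}p\leq3+\frac{R_K}2+\Big(1+\frac\delta2\Big)\log\Theta\leq\Big(1-\frac\delta2\Big)\log A+4\cL_K+3.
$$
On the other hand, Mertens' estimate $\big|\sum_{p\leq x}\frac{\log p}p-\log x\big|\leq2$ gives
$$
\sum_{w<p\leq A/n}\frac{\log p}p\geq\log A-\log(2n^3)-4\geq\log A-3\cL_K-4.
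$$
By~\eqref{eq:ramified}, the ramified primes contribute at most $R_K$ to the last sum. All the other primes in it belong to $\cP'$ or to $\cP_M$. The proposition follows by subtraction, since $\cL_K\geq1$.
\end{proof}

\begin{remark}
For a biquadratic field and $\#M=1$, Proposition~\ref{prop:mertens} is a lower bound for the primes which split in a quadratic subfield, of the kind which underlies~\cite{OpenAI}. What matters for us is that the error term involves only the root discriminant and the logarithm of the degree.
\end{remark}

\begin{corollary}
\label{cor:many}
For every $X_0\geq2$ there is an $X\geq X_0$, with $\log X\ll\delta^{-1}(\cL_K+\log X_0)$, such that $\cP_M$ contains at least $X^{1/2}$ primes $p\leq X$.
\end{corollary}
\begin{proof}
Let $A$ be the least integer such that $\frac\delta2\log A>15\cL_K+\log X_0+8$. Then $A\geq(2n)^4$ and $\log A\ll\delta^{-1}(\cL_K+\log X_0)$. Let $p_1<p_2<\cdots$ be the elements of $\cP_M$. If no $X\in[X_0,A]$ has the required property, then $p_j>j^2$ whenever $X_0\leq p_j\leq A$. Since $\log p\leq2p^{1/4}$, we obtain
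$$
\sum_{p\in\cP_M,\;p\leq A}\frac{\log p}p\leq\log X_0+2+2\sum_{j\geq1}j^{-3/2}<\log X_0+8.
$$
This contradicts Proposition~\ref{prop:mertens}.
\end{proof}

\section{The split prime lemma}
\label{sect:split}

We can now produce, in any normal CM field, many prime ideals which are not fixed by complex conjugation.

\begin{proposition}
\label{prop:split}
Let $K$ be a normal CM field of degree $n$ and let $X_0\geq2$. There is an $X\geq X_0$, with
$$
\log X\ll n^{2/3}(\cL_K+\log X_0),
$$
such that at least $X^{1/2}$ primes $p\leq X$ have the following property: no decomposition group above $p$ in $\Gal(K/\Q)$ contains the complex conjugation $\tau$.
\end{proposition}
\begin{proof}
We apply Lemma~\ref{lem:group} of the appendix to $G=\Gal(K/\Q)$ and to its central involution $\tau$.

In case $(i)$, let $M$ be the set of non-trivial elements of odd order. It is a union of conjugacy classes, of density $\delta\geq\frac12n^{-2/3}$. The decomposition groups above a prime of $\cP_M$ have odd order, so they do not contain $\tau$. We conclude by Corollary~\ref{cor:many}.

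In case $(ii)$, we have a subgroup $H\ni\tau$ of index at most $n^{2/3}$ and a homomorphism $\psi\colon H\to\C^\times$ with $\psi(\tau)=-1$. We apply Corollary~\ref{cor:weiss} to $F=K^H$ and $L=K^{\ker\psi}$, with $\log X=c_2n^{2/3}\cL_K+\log X_0$. Each of the primes $p$ that it provides is unramified in $K$ and lies below a prime ideal of degree one of $L$. Hence one of the decomposition groups above $p$ is contained in $\ker\psi$, and does not contain $\tau$. Since $\tau$ is central, the same holds for the conjugates of this group.
\end{proof}

\section{Proof of the main theorem}
\label{sect:proofs}

The field $F$ of Proposition~\ref{prop:machine} need not be the whole of $K$, and its root discriminant may be much smaller than that of $K$. For this reason we choose the primes by looking at a minimal normal CM subfield, which will be contained in $F$.

\begin{proof}[Proof of Theorem~\ref{teo:main}]
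Let $\e>0$ and let $r$ be as in Proposition~\ref{prop:machine}. We may assume $n\geq r^2$. Let $G=\Gal(K/\Q)$, and let $a$ be the largest order of an element of $G$. Then $K$ is a cyclic extension of degree $a$ of a subfield, and Theorem~\ref{teo:abelian} gives
\begin{equation}
\label{eq:first}
E_K^2\gg_\e a\,n^{-\e}.
\end{equation}

Let $N_0$ be a normal subgroup of $G$ which is maximal among those not containing~$\tau$. The field $K_0=K^{N_0}$ is normal, and complex conjugation is a non-trivial central element of its Galois group. So $K_0$ is a CM field; let $n_0\leq n$ be its degree. We apply Proposition~\ref{prop:split} to $K_0$, with $X_0=n$. We obtain a real number $X$ with
\begin{equation}
\label{eq:X}
\log X\ll n_0^{2/3}(R_{K_0}+\log2n),
\end{equation}
and a set $\cP$ of at least $X^{1/2}\geq r$ primes $p\leq X$.

For each $p\in\cP$ we choose a prime ideal $\fp\mid p$ of $K$, which may be ramified, and we denote by $D_\fp\subseteq G$ its decomposition group. The image of $D_\fp$ in $G/N_0$ is a decomposition group above $p$ for $K_0$. Hence
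\begin{equation}
\label{eq:notin}
\tau\notin D_\fp N_0.
\end{equation}
In particular $\fp\neq\bar\fp$. The residue degree of $\fp$ is the order of a cyclic quotient of $D_\fp$, so it is at most $a$.

Let $F$ be the field generated by all the conjugates of the numbers $\alpha_\fp$. It is normal, so $N=\Gal(K/F)$ is a normal subgroup of $G$. Since $N$ fixes $\alpha_\fp$, it fixes $\fp$ by~\eqref{eq:alpha}; that is, $N\subseteq D_\fp$. By~\eqref{eq:notin} the normal subgroup $NN_0$ does not contain $\tau$. The maximality of $N_0$ then forces $N\subseteq N_0$. Thus $K_0\subseteq F$ and $R_F\geq R_{K_0}$.

Proposition~\ref{prop:machine}, applied with $f=a$, and~\eqref{eq:X} now give
\begin{equation}
\label{eq:second}
E_K^2\,a^2\gg_\e n^{1-\e}n_0^{-2/3}.
\end{equation}
Multiplying~\eqref{eq:second} by the square of~\eqref{eq:first}, we get
$$
E_K^6\gg_\e n^{1-3\e}n_0^{-2/3}\geq n^{1/3-3\e},
$$
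which proves the theorem.
\end{proof}

\begin{remark}
The proof shows that $E_K\gg_\e n^{1/6-\e}n_0^{-1/9}$, where $n_0$ is the least degree of a normal CM subfield of $K$. For example, $E_K\gg_\e n^{1/6-\e}$ for every normal CM field which contains an imaginary quadratic field.
\end{remark}

\appendix

\section{On finite groups with a central involution}
\label{groups}

\begin{lemma}
\label{lem:group}
Let $G$ be a finite group of order $n$, and let $\tau$ be a central element of order $2$. At least one of the following holds.
\begin{enumerate}[(i)]
\item $G$ has at least $\frac12n^{1/3}$ non-trivial elements of odd order.
\item There are a subgroup $H\ni\tau$ of index at most $n^{2/3}$ and a homomorphism $\psi\colon H\to\C^\times$ with $\psi(\tau)=-1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $n=2^sq$ with $q$ odd. Assume first that $q\geq n^{1/3}$, so that $q\geq3$. By a theorem of Frobenius (see~\cite{IsaacsRobinson}), the number of solutions of $x^q=1$ in $G$ is a multiple of $q$. Hence there are at least $q-1\geq q/2$ non-trivial solutions, and $(i)$ holds.

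Assume now that $q<n^{1/3}$, and let $S$ be a Sylow $2$-subgroup. It contains $\tau$, because $\tau$ is central. Since $\tau\neq1$, some irreducible character $\chi$ of $S$ satisfies $\chi(\tau)=-\chi(1)$. As $S$ is nilpotent, $\chi$ is induced from a linear character $\psi$ of a subgroup $H$ (see~\cite[Chapter 6]{Isaacs}), and $[S:H]=\chi(1)\leq2^{s/2}$. The formula for an induced character at a central element shows that $\tau\in H$ and $\psi(\tau)=-1$. Finally
$$
[G:H]\leq2^{s/2}q=(qn)^{1/2}\leq n^{2/3},
$$
and $(ii)$ holds.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AmorosoDavid}
F.~Amoroso and S.~David.
Le probl\`eme de Lehmer en dimension sup\'erieure.
{\em J. Reine Angew. Math.}, 513:145--179, 1999.

\bibitem{AmorosoDvornicich2000}
F.~Amoroso and R.~Dvornicich.
A lower bound for the height in abelian extensions.
{\em J. Number Theory}, 80:260--272, 2000.

\bibitem{AmorosoDvornicich2003}
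F.~Amoroso and R.~Dvornicich.
Lower bounds for the height and size of the ideal class group in CM-fields.
{\em Monatsh. Math.}, 138:85--94, 2003.

\bibitem{AmorosoViada}
F.~Amoroso and E.~Viada.
Small points on rational subvarieties of tori.
{\em Comment. Math. Helv.}, 87:355--383, 2012.

\bibitem{BSTTTZ}
M.~Bhargava, A.~Shankar, T.~Taniguchi, F.~Thorne, J.~Tsimerman, and Y.~Zhao.
Bounds on $2$-torsion in class groups of number fields and integral points on elliptic curves.
{\em J. Amer. Math. Soc.}, 33:1087--1099, 2020.

\bibitem{BoydKisilevsky}
D.~W. Boyd and H.~Kisilevsky.
On the exponent of the ideal class groups of complex quadratic fields.
{\em Proc. Amer. Math. Soc.}, 31:433--436, 1972.

\bibitem{Couveignes}
J.-M. Couveignes.
Enumerating number fields.
{\em Ann. of Math.}, 192:487--497, 2020.

\bibitem{HeathBrown}
D.~R. Heath-Brown.
Imaginary quadratic fields with class group exponent $5$.
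{\em Forum Math.}, 20:275--283, 2008.

\bibitem{HLX}
X.-D. Hou, K.~H. Leung, and Q.~Xiang.
A generalization of an addition theorem of Kneser.
{\em J. Number Theory}, 97:1--9, 2002.

\bibitem{Isaacs}
I.~M. Isaacs.
{\em Character theory of finite groups}.
Academic Press, 1976.

\bibitem{IsaacsRobinson}
I.~M. Isaacs and G.~R. Robinson.
On a theorem of Frobenius: solutions of $x^n=1$ in finite groups.
{\em Amer. Math. Monthly}, 99:352--354, 1992.

\bibitem{LMO}
J.~C. Lagarias, H.~L. Montgomery, and A.~M. Odlyzko.
A bound for the least prime ideal in the Chebotarev density theorem.
{\em Invent. Math.}, 54:271--296, 1979.

\bibitem{LouboutinOkazaki}
S.~Louboutin and R.~Okazaki.
Exponents of the ideal class groups of CM number fields.
{\em Math. Z.}, 243:155--159, 2003.

\bibitem{Odlyzko}
A.~M. Odlyzko.
Some analytic estimates of class numbers and discriminants.
{\em Invent. Math.}, 29:275--286, 1975.

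\bibitem{OpenAI}
OpenAI.
Uniform exclusion of Landau--Siegel zeros.
Preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem{Philippon}
P.~Philippon.
Lemmes de z\'eros dans les groupes alg\'ebriques commutatifs.
{\em Bull. Soc. Math. France}, 114:355--383, 1986.

\bibitem{Silverman}
J.~H. Silverman.
Lower bounds for height functions.
{\em Duke Math. J.}, 51:395--403, 1984.

\bibitem{Stark}
H.~M. Stark.
Some effective cases of the Brauer--Siegel theorem.
{\em Invent. Math.}, 23:135--152, 1974.

\bibitem{TZ17}
J.~Thorner and A.~Zaman.
An explicit bound for the least prime ideal in the Chebotarev density theorem.
{\em Algebra Number Theory}, 11:1135--1197, 2017.

\bibitem{TZ19}
J.~Thorner and A.~Zaman.
A unified and improved Chebotarev density theorem.
{\em Algebra Number Theory}, 13:1039--1068, 2019.

\bibitem{Weinberger}
P.~J. Weinberger.
Exponents of the class groups of complex quadratic fields.
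{\em Acta Arith.}, 22:117--124, 1973.

\bibitem{Weiss}
A.~Weiss.
The least prime ideal.
{\em J. Reine Angew. Math.}, 338:56--94, 1983.

\end{thebibliography}

\end{document}
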